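# Global existence and partial regularity for the Yang–Mills flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions $n\ge5$ the Yang–Mills flow develops singularities in finite time. We prove that it can always be continued past them. Every finite-energy connection on a closed manifold is the initial value of a global weak solution that is smooth, modulo gauge, outside a closed set of parabolic codimension four. Every time slice of this set is $(n-4)$-rectifiable. The solution agrees with the classical one while the latter exists, and it subconverges at infinite time to a Yang–Mills connection. We also construct controlled Coulomb gauges for arbitrary $L^2$ connections whose curvature has small Morrey norm, and prove partial regularity of stationary weak Yang–Mills connections in every dimension.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $n$, and let $E\to M$ be a vector bundle with compact structure group $G\subset U(m)$. The Yang–Mills flow
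$$\partial_tA=-D_A^*F_A \tag{YM}$$
is the gradient flow of $\mathcal E(A)=\frac12\int_M|F_A|^2$.

### Previous results

Smooth solutions exist for all time when $n\le3$ (Råde [Rå]) and on holomorphic bundles over Kähler manifolds (Donaldson [Do]). For $n=4$, Struwe [St] constructed weak solutions and Waldron [W2] excluded finite-time singularities.

For $n\ge5$, singularities do form in finite time (Naito [Na], Weinkove [We]). The general existence theory stops at the first one. Casey, Chan and Hong [CCH] obtain solutions up to that time for $W^{1,n/2}$ data, and global solutions when the curvature is small in $L^{n/2}$. Hong–Tian [HT], Kelleher–Streets [KS] and Waldron [W1] developed a compactness theory for sequences of smooth solutions. In particular, [W1] proves that the singular set at the first singular time is $(n-4)$-rectifiable. These results presuppose smooth solutions, so they do not continue the flow.

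For harmonic maps, Chen and Struwe [CS] constructed global partially regular flows in 1989, using a Ginzburg–Landau approximation. To my knowledge, the Yang–Mills analogue has remained open for every $n\ge5$, even without the partial regularity.

There is a related gap in the elliptic theory. Meyer–Rivière [MR] and Tao–Tian [TT] extended Uhlenbeck's gauge theorem [Uh] to Morrey spaces, for connections that are suitably approximable or already smooth off a small set. Petrache and Rivière [PR1, PR2] introduced a variational class of weak connections, defined by a slicing condition. Caniato and Rivière [CR] proved the gauge theorem and partial regularity in that class when $n=5$.

### Results

From now on $n\ge5$. We work in the full energy space
$$\mathcal A=\{A\in L^2:\ F_A=dA+A\wedge A\in L^2\},$$
where the curvature is taken in distributions. No slicing or approximability condition is imposed.

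A time-dependent connection is a *weak solution* of (YM) if $A$, $V=\partial_tA$ and $F=F_{A(t)}$ are locally square integrable in space-time, and
$$\iint\langle V,\phi\rangle+\langle F,D_A\phi\rangle=0 \tag{1.1}$$
for all smooth compactly supported $\operatorname{ad}E$-valued spatial 1-forms $\phi$.

A point is *regular* if it has a neighbourhood $U\times I$ on which $g(A)$ is smooth for some time-independent $g\in H^1(U,G)$. Then $g(A)$ solves (YM) classically there. The remaining points form the closed *singular set* $\Sigma$, with time slices $\Sigma_t$. We write $\mathcal P^k$ for parabolic Hausdorff measure, so space-time has dimension $n+2$.

**Theorem A.** *Let $A_0\in\mathcal A(M)$ and $\mathcal E_0=\mathcal E(A_0)$. There is a weak solution $A\in C([0,\infty);L^2)$ on $M\times(0,\infty)$, with $A(0)=A_0$, having the following properties. Here $C=C(M,G)$.*

1. *For every $t$, we have $A(t)\in\mathcal A(M)$ and $\mathcal E(A(t))+\int_0^t\|\partial_tA\|_2^2\le\mathcal E_0$.*
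2. *For every $t>0$, the set $\Sigma_t$ is $(n-4)$-rectifiable, and*
$$\mathcal H^{n-4}(\Sigma_t)\le C\mathcal E_0,\qquad \mathcal P^{n-2}\big(\Sigma\cap(M\times(0,t])\big)\le C\mathcal E_0\,t .$$
3. *Suppose $A_0$ is smooth, and let $[0,T)$ be the maximal interval of the classical solution. Every weak solution with initial value $A_0$ satisfying (1) equals the classical solution on $[0,T)$. If $T<\infty$, then $\Sigma_T$ is exactly the set of points near which the classical curvature is unbounded.*
4. *Every sequence $t_k\to\infty$ has a subsequence along which $A(t_k)$ converges, locally smoothly modulo gauge, to a smooth Yang–Mills connection on a bundle over $M\setminus\Sigma_\infty$. The set $\Sigma_\infty$ is closed and $(n-4)$-rectifiable, with $\mathcal H^{n-4}(\Sigma_\infty)\le C\mathcal E_0$.*

Uniqueness after a singularity is not asserted; see Gastel [Ga] for examples of nonuniqueness. The theorem does not decide the conjecture in [W1] that $\mathcal H^{n-4}(\Sigma_T)=0$.

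The proof rests on two local theorems. For a ball $B\subset\mathbb R^N$, let $\lambda B$ be its concentric dilate, and put
$$[f]_B=\sup_{x,\,r}\ r^{4-N}\int_{B\cap B_r(x)}|f|^2 .$$

**Theorem B.** *Let $N\ge5$. There are $\varepsilon_1,C>0$, depending only on $N$ and $G$, such that the following holds. If $A\in\mathcal A(B)$ and $[F_A]_B\le\varepsilon_1$, there is $g\in H^1(B,G)$ for which $a=g(A)$ satisfies*
$$d^*a=0,\qquad [\nabla a]_{\frac12B}+[\,|a|^2\,]_{\frac12B}\le C[F_A]_B .$$

Fix finitely many charts $\overline{B_2}\to M$, with trivializations of $E$, such that the images of $B_1$ cover $M$. A *coordinate ball* is a Euclidean ball inside one of these copies of $B_1$.

**Theorem C.** *There is $\varepsilon_*=\varepsilon_*(M,G)>0$ such that the following holds. Let $A$ be a weak solution on $B\times I$, where $B$ is a coordinate ball and $I$ is an open interval. If $[F(t)]_B\le\varepsilon_*$ for a.e. $t$, then every point of $B\times I$ is regular. On each compact subset, $|F|$ is bounded independently of $A$.*

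**Corollary D.** *On any Riemannian $n$-manifold, a stationary weak Yang–Mills connection of class $\mathcal A_{\rm loc}$ is smooth modulo gauge outside a closed set of $\mathcal H^{n-4}$-measure zero.*

*Moreover, given $\bar A\in\mathcal A(B_2)$, the energy attains its minimum among connections in $\mathcal A(B_2)$ that are $H^1$-gauge equivalent to $\bar A$ on $B_2\setminus\overline{B_1}$. Every minimizer has this regularity in $B_1$.*

Thus the partial regularity theorem of [CR], and the interior form of its gauge theorem, hold in all dimensions and without a slicing condition.

### Method

The starting point is a nonlinear Poincaré inequality valid throughout $\mathcal A$, with no smallness assumption. Its flat case is due to Auckly and Kapitanski [AK], and averaging over radial gauges appears in [TT]. The inequality implies that curvature and the Yang–Mills operator pass to weak limits; compare Chen–Giron [CG] for connections in $L^p$, $p>2$.

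We can then construct the flow by minimizing a weighted space-time functional. This is the elliptic regularization of Ilmanen [Il] and De Giorgi; see also [ST, LSSW]. Domain variations yield Hamilton's monotonicity formula [Ha] for the limiting energy measure.

For Theorem B, we minimize the $L^2$ norm over a gauge orbit and use methods from the theory of minimizing harmonic maps. Y. Wang [Wa] studied such gauges in dimension four. The rectifiability argument follows [W1].

## 2. The energy space

On a nontrivial bundle we identify a connection with its difference from a fixed smooth reference connection. Gauge transformations act by $g(A)=gAg^{-1}-dg\,g^{-1}$. Hence
$$dg=gA-g(A)g,\qquad |dg|\le|A|+|g(A)|. \tag{2.1}$$
We write $g\phi$ for the action on forms with values in $E$ or $\operatorname{ad}E$, so that $\nabla_{g(A)}(g\phi)=g\nabla_A\phi$. The symbol $\#$ denotes a bilinear expression with smooth coefficients.

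A *test section* is a compactly supported section of class $H^1\cap L^\infty$. If $A\in L^2$ and $\phi$ is a test section, its mollifications satisfy $\nabla_A\phi_k\to\nabla_A\phi$ in $L^2$, by dominated convergence. So a distributional equation such as $D_A^*\omega=f$, with $\omega,f\in L^2$, may be paired with any test section. Test sections are preserved by $H^1$ gauge transformations. Such equations are therefore gauge covariant.

The distributional curvature is characterized by
$$\int\langle F_As,\omega\rangle=\int\langle D_As,D_A^*\omega\rangle \tag{2.2}$$
for smooth compactly supported sections $s$ of $E$ and $E$-valued 2-forms $\omega$. For $A\in\mathcal A$ this extends to test sections. It follows that $H^1$ gauge transformations preserve $\mathcal A$, and $F_{g(A)}=gF_Ag^{-1}$.

If $A\in\mathcal A_{\rm loc}$, then $dA\in L^1_{\rm loc}$. Mollification and a partition of unity give smooth $A_k$ with
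$$A_k\to A\ \text{ in }L^2_{\rm loc},\qquad F_{A_k}\to F_A\ \text{ in }L^1_{\rm loc}. \tag{2.3}$$
For $A\in\mathcal A(B)$, a preliminary dilation gives convergence on the whole ball. This $L^1$ convergence of curvature is all we need.

A connection on $M\times\mathbb R$ is *temporal* if it has no $dt$ component.

**Lemma 2.1.**

(a) *If $B\subset\mathbb R^N$ has radius $r$ and $A\in\mathcal A(B)$, there is $g\in H^1(B,G)$ with*
$$\int_B|g(A)|^2\le2^{N+2}r^2\int_B|F_A|^2 . \tag{2.4}$$

(b) *If $\mathbb B\in\mathcal A_{\rm loc}(M\times\mathbb R)$ is temporal for $t<0$, there is $g\in H^1_{\rm loc}$, equal to the identity for $t<0$, such that $g(\mathbb B)$ is temporal.*

*Proof.* Suppose $A_k\to A$ in $L^2$ and $|g_k(A_k)|\le f_k$, where $f_k\to f$ in $L^1$ and $f\in L^2$. By (2.1), the $dg_k$ are equi-integrable. A subsequence of $g_k$ therefore converges a.e. and weakly in $W^{1,1}$ to some $g$. Then $g_k(A_k)\rightharpoonup g(A)$ in $L^1$, so $|g(A)|\le f$. By (2.1), $g\in H^1$. We apply this observation to the approximations (2.3).

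(a) For $y\in B$ put $T_yf(x)=2r\int_0^1|f|(sx+(1-s)y)\,ds$. In the radial gauge centred at $y$, the smooth connection $A_k$ is pointwise bounded by $T_yF_{A_k}$. For $p=1,2$,
$$\frac1{|B|}\int_B\|T_yf\|_{L^p(B)}^p\,dy\le2^N(2r)^p\|f\|^p_{L^p(B)}.$$
To see this, use Jensen's inequality, and integrate first in $x$ when $s\ge\frac12$ and first in $y$ otherwise.

Along a subsequence, $T_yF_{A_k}\to T_yF_A$ in $L^1$ for a.e. $y$. Choose such a $y$ for which $\|T_yF_A\|_2^2$ is at most its average. The observation gives (2.4).

(b) Let $\mathbb B_k$ be the smooth approximations. Pass to a subsequence, and choose $s<0$ such that $\mathbb B_k(\cdot,s)$ converges in $L^2(M)$. Let $g_k$ put $\mathbb B_k$ in temporal gauge, with $g_k(\cdot,s)=1$. Then
$$|g_k(\mathbb B_k)|(x,t)\le|\mathbb B_k|(x,s)+\Big|\int_s^t|F_{\mathbb B_k}|(x,\tau)\,d\tau\Big| .$$
The right side converges in $L^1_{\rm loc}$ to a function in $L^2_{\rm loc}$. The observation gives $g\in H^1_{\rm loc}$ with $g(\mathbb B)$ temporal. For $t<0$, the $dt$ component of $\mathbb B_k$ tends to zero in $L^2_{\rm loc}$. So does $\partial_tg_k$, and hence $g=1$ there. ∎

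In the next two proofs, $\{\chi_\ell\}$ is a partition of unity on $\mathbb R^N$ subordinate to balls $B_\ell$ of small radius $r$, with bounded overlap and $|d\chi_\ell|\le C/r$. Only balls meeting the support of the given section matter.

**Proposition 2.2 (weak closure).** *On any manifold, let $A_j\in\mathcal A_{\rm loc}$ satisfy $A_j\rightharpoonup A$ and $F_{A_j}\rightharpoonup F$ in $L^2_{\rm loc}$. Then $F=F_A$. Moreover, for each smooth compactly supported $\phi$ there are, along a subsequence, test sections $\phi_j$ supported in $\operatorname{spt}\phi$ such that*
$$\phi_j\to\phi,\qquad\nabla_{A_j}\phi_j\to\nabla_A\phi\qquad\text{strongly in }L^2 .$$

*Proof.* We may assume $\phi$ is supported in a chart. Fix $r$, and let $a_{j\ell}=g_{j\ell}(A_j)$ satisfy (2.4) on $B_\ell$. By (2.1), along a subsequence $g_{j\ell}\to g_\ell$ a.e. and weakly in $H^1$. Thus $a_{j\ell}\rightharpoonup a_\ell=g_\ell(A)$, and
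$$\sum_\ell\int_{B_\ell}|a_{j\ell}|^2+|a_\ell|^2\le Cr^2 .$$
Set $\phi_j^r=\sum_\ell g_{j\ell}^{-1}g_\ell(\chi_\ell\phi)$. Then $\phi_j^r\to\phi$ in $L^2$, and
$$\nabla_{A_j}\phi^r_j=\sum_\ell g_{j\ell}^{-1}g_\ell\nabla_A(\chi_\ell\phi)+\sum_\ell g_{j\ell}^{-1}(a_{j\ell}-a_\ell)g_\ell(\chi_\ell\phi).$$
The first sum tends strongly to $\nabla_A\phi$, by dominated convergence. The second has $L^2$ norm at most $Cr\|\phi\|_\infty$. A diagonal choice with $r\to0$ gives $\phi_j$.

Apply this construction to both $s$ and $\omega$ in (2.2). The approximating sections are uniformly bounded, so both sides pass to the limit. Hence $F=F_A$. ∎

**Lemma 2.3 (Bianchi identity).** *Every $A\in\mathcal A_{\rm loc}$ satisfies $D_AF_A=0$.*

*Proof.* The assertion is local and independent of the metric, so we work in $\mathbb R^N$. Let $\phi$ be a smooth compactly supported $\mathfrak g$-valued 3-form. Let $a_\ell=g_\ell(A)$ satisfy (2.4), and let $c_\ell$ be the mean of $g_\ell\phi$ on $B_\ell$. The ordinary Poincaré inequality gives
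$$\sum_\ell\int_{B_\ell}|g_\ell^{-1}c_\ell-\phi|^2\le Cr^2 .$$
Thus $\phi^r=\sum\chi_\ell g_\ell^{-1}c_\ell$ tends to $\phi$ in $L^2$. Also
$$\nabla_A\phi^r=\sum_\ell d\chi_\ell\otimes(g_\ell^{-1}c_\ell-\phi)+\sum_\ell\chi_\ell g_\ell^{-1}[a_\ell,c_\ell]$$
is bounded in $L^2$, so it converges weakly to $\nabla_A\phi$. Gauge covariance and $d(da_\ell)=0$ give
$$\Big|\int\langle F_A,D_A^*\phi^r\rangle\Big|=\Big|\sum_\ell\int\langle F_{a_\ell},D_{a_\ell}^*(\chi_\ell c_\ell)\rangle\Big|\le C\sum_\ell\int_{B_\ell}\frac{|a_\ell|^2}r+|a_\ell||F_A|\le Cr .$$
Let $r\to0$. ∎

## 3. Coulomb gauges

We use three standard results. Means over a ball are written $\operatorname{avg}_B$, and $h_B=\operatorname{avg}_Bh$.

**Luckhaus lemma** [Si, §2.7, Corollary 1]. For each $\eta>0$ there are $\delta_\eta,C_\eta>0$ as follows. If $h\in H^1(B_r,G)$ and $r^{2-N}\int_{B_r}|dh|^2\le\delta_\eta$, there are $s\in(r/2,r)$ and $w\in H^1(B_s,G)$, equal to $h$ on $\partial B_s$, with
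$$\int_{B_s}|dw|^2\le\eta\int_{B_r}|dh|^2+C_\eta r^{-2}\int_{B_r}|h-h_{B_r}|^2 .$$

**Gehring lemma** [Gi, Chapter V, Proposition 1.1]. Let $1<s<2$, and let $\eta$ be small depending on $N$ and $s$. Suppose $v\in L^2$ and $f\in L^3$ are nonnegative and satisfy, on all balls in a domain,
$$\operatorname{avg}_{\frac12B}v^2\le\eta\operatorname{avg}_Bv^2+K(\operatorname{avg}_Bv^s)^{2/s}+K\operatorname{avg}_Bf^2 .$$
Then there are $p\in(2,3]$ and $C$, depending only on $N,s,K$, such that
$$(\operatorname{avg}_{\frac12B}v^p)^{1/p}\le C(\operatorname{avg}_Bv^2)^{1/2}+C(\operatorname{avg}_Bf^3)^{1/3}.$$

**Fefferman–Phong inequality** [Fe]. Let $W\ge0$ and $1<s\le N/2$. If $r^2(\operatorname{avg}_{B_r}W^s)^{1/s}\le K$ for all balls, then $\int Wv^2\le C_{N,s}K\int|\nabla v|^2$ for all $v\in H^1(\mathbb R^N)$.

We also need a linear lemma.

**Lemma 3.1.** *On a closed manifold $X$ there are $\delta,C>0$ as follows. Let $K$ be an endomorphism field on vector-valued forms, with $\||K|v\|_2\le\delta\|v\|_{H^1}$ for all functions $v\in H^1$. If $\omega,f\in L^2$ and $(d+d^*+K)\omega=f$, then $\omega\in H^1$ and $\|\omega\|_{H^1}\le C(\|f\|_2+\|\omega\|_2)$.*

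*Proof.* The operator $d+d^*$ is elliptic and self-adjoint. So $d+d^*+i$ is an isomorphism $H^1\to L^2$ and $L^2\to H^{-1}$. The operator $K$ is small between the first pair of spaces and, by duality, between the second. Hence $(d+d^*+i+K)\omega'=f+i\omega$ has a solution $\omega'\in H^1$ with the stated bound. Uniqueness in $L^2$ gives $\omega'=\omega$. ∎

### Proof of Theorem B

By scaling, take $B=B_1$. Put $\varepsilon=[F_A]_B$. Choose $a=g(A)$ minimizing $\int_B|g(A)|^2$ over $g\in H^1(B,G)$. A minimizer exists by (2.1) and weak compactness. Varying by $e^{s\xi}$ gives $d^*a=0$.

For a ball $B'\subset B$ of radius $r$ and $h\in H^1(B',G)$, put
$$\alpha(B')=r^{2-N}\!\int_{B'}|a|^2,\qquad\alpha_h(B')=r^{2-N}\!\int_{B'}|h(a)|^2,\qquad\beta(B')=r^{4-N}\!\int_{B'}|F_A|^2 .$$
By (2.4), on each ball there is an $h$ with $\alpha_h\le C\beta\le C\varepsilon$. In particular, $\alpha(B)\le C\varepsilon$.

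*Step 1: a Caccioppoli inequality.* We claim that if $\alpha(B')+\alpha_h(B')$ is small depending on $\eta$, then
$$\alpha(\tfrac12B')\le\eta\,\alpha(B')+C_\eta\big(\operatorname{avg}_{B'}|h-h_{B'}|^2+\alpha_h(B')\big). \tag{3.1}$$
Indeed, $|dh|\le|a|+|h(a)|$, so the Luckhaus lemma supplies $w$ on a concentric ball $B_s$. The map $k=w^{-1}h$, extended by the identity, lies in $H^1(B,G)$. On $B_s$ we have $|k(a)|\le|h(a)|+|dw|$. Minimality gives
$$\int_{B_s}|a|^2\le2\int_{B_s}|h(a)|^2+2\int_{B_s}|dw|^2 .$$
This proves (3.1), after renaming $\eta$.

*Step 2: decay.* We claim that there are $\theta\in(0,\frac12]$ and $\kappa>0$ such that $\alpha(B')\le\kappa$ implies
$$\alpha(\theta B')\le\theta^{3/2}\alpha(B')+C\beta(B'). \tag{3.2}$$

Consider minimizers $a_j$, restricted to subballs and rescaled to $B_1$, with $\alpha_j(B_1)=\delta_j^2\to0$ and $\beta_j(B_1)=o(\delta_j^2)$. Choose $h_j$ so that $c_j=h_j(a_j)$ has $L^2$ norm $o(\delta_j)$. We have $dh_j=h_ja_j-c_jh_j$ and $d^*a_j=0$. So for $\zeta\in C_c^\infty(B_1)$,
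$$\int dh_j\cdot d\zeta=-\int\zeta\,dh_j\cdot a_j-\int c_jh_j\cdot d\zeta=o(\delta_j).$$
Therefore $(h_j-(h_j)_{B_1})/\delta_j$ subconverges in $L^2$ to a harmonic function $v$ with $\|dv\|_2\le1$. Interior estimates give $\operatorname{avg}_{B_\rho}|v-v_{B_\rho}|^2\le C\rho^2$.

Along this subsequence, put $d_k=\limsup_j\delta_j^{-2}\alpha_j(B_{2^{-k}})$. Applying (3.1) with $h=h_j$ and $\eta=\frac14$ gives $d_{k+1}\le\frac14d_k+C4^{-k}$. Thus $d_k\le C(k+1)4^{-k}$, with $C=C(N,G)$. Fix $\theta=2^{-k}$ so that this bound is strictly less than $\theta^{3/2}$.

By contradiction, there is $\kappa>0$ such that $\alpha(\theta B')\le\theta^{3/2}\alpha(B')$ whenever $\alpha(B')\le\kappa$ and $\beta(B')\le\kappa\alpha(B')$. If instead $\beta(B')>\kappa\alpha(B')$, then $\alpha(\theta B')\le\theta^{2-N}\kappa^{-1}\beta(B')$. This proves (3.2).

Iterate (3.2), starting from balls of radius $\frac18$. For $\varepsilon_1$ small we obtain
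$$\alpha(B')\le C\varepsilon\le\kappa\qquad\text{for all }B'\subset\tfrac78B. \tag{3.3}$$

*Step 3: higher integrability.* Put
$$f(x)^2=\sup_{\rho>0}\rho^{2-N}\int_{B\cap B_\rho(x)}|F_A|^2 .$$
On a ball $B'$ of radius $r$, separate the radii $\rho\ge r$ and $\rho<r$. With $\mathcal M$ the Hardy–Littlewood maximal operator, this gives
$$f^2\le\varepsilon r^{-2}+C\varepsilon^{1/2}\,\mathcal M\big(1_{B\cap2B'}|F_A|^2\big)^{1/2}.$$
The weak $L^1$ bound for $\mathcal M$ implies $\operatorname{avg}_{B'}(\mathcal Mw)^{3/4}\le C(r^{-N}\|w\|_1)^{3/4}$. Hence $(\operatorname{avg}_{B'}f^3)^{1/3}\le C\sqrt\varepsilon/r$.

Now let $B'\subset\frac78B$, and use (3.1) with $\alpha_h\le C\beta$. Apply the Sobolev–Poincaré inequality to $h$, with $s=2N/(N+2)$. Since $r^{-2}\beta(B')\le C\inf_{B'}f^2$, we get
$$\operatorname{avg}_{\frac12B'}|a|^2\le C\eta\operatorname{avg}_{B'}|a|^2+C_\eta(\operatorname{avg}_{B'}|a|^s)^{2/s}+C_\eta\operatorname{avg}_{B'}f^2 .$$
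Fix $\eta$ small, and then $\varepsilon_1$ small. The Gehring lemma and (3.3) give $(\operatorname{avg}_{\frac12B'}|a|^p)^{1/p}\le C\sqrt\varepsilon/r$ for some $p\in(2,3]$. The Fefferman–Phong inequality now yields
$$\int_{\frac34B}|a|^2v^2\le C\varepsilon\int_{\mathbb R^N}|\nabla v|^2\qquad\text{for }v\in H^1(\mathbb R^N). \tag{3.4}$$

*Step 4: conclusion.* Let $x\in\frac12B$ and $r\le\frac18$. Take a cutoff $\chi$ supported in $B_{2r}(x)$, equal to one on $B_r(x)$, with $|d\chi|\le C/r$. The form $\omega=\chi a$ satisfies
$$(d+d^*)\omega+1_{\frac34B}\,a\wedge\omega=\chi F_a+d\chi\#a .$$
Place $B$ in a fixed flat torus. By (3.4), Lemma 3.1 applies. Together with (3.3), it gives $\int|\nabla\omega|^2\le C\varepsilon r^{N-4}$. Taking $v=|\omega|$ in (3.4) gives the same bound for $\int\chi^2|a|^4$. Larger balls are handled by covering. ∎

The estimates (3.2)–(3.4) are scale invariant, and we use them again below.

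## 4. Proof of Theorem C

The hypothesis passes to smaller cylinders. We may therefore assume $A,V,F\in L^2(B\times I)$, and it suffices to prove the conclusions on $Q=\frac12B\times I$.

### Step 1: a covariant derivative of the curvature

For a.e. $t$, we have $D_AF=0$ and $D_A^*F=-V$ on $B$. Put $A(t)$ in the gauge $a$ of Theorem B. For $\chi\in C_c^\infty(\frac12B)$, regard $\omega=\chi F_a$ as a matrix-valued form on $M$. It satisfies $(d+d^*+K)\omega=f$, where
$$|K|\le C|a|1_{\frac12B},\qquad |f|\le C(|\chi||V|+|d\chi||F|).$$
Inequality (3.4), with a fixed cutoff for the chart, shows that Lemma 3.1 applies when $\varepsilon_*$ is small. Thus $F_a\in H^1_{\rm loc}(\frac12B)$, and
$$\int\chi^2|\nabla_AF|^2\le C_\chi\int_B|V|^2+|F|^2 .$$
This estimate is gauge invariant. Hence $\nabla_AF\in L^2_{\rm loc}(Q)$ in the original gauge. No regularity in time of the auxiliary gauges is needed.

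In the gauge $a$ we also have the weak Weitzenböck formula
$$\Big|\int\langle D_a\omega,D_a\phi\rangle+\langle D_a^*\omega,D_a^*\phi\rangle-\langle\nabla_a\omega,\nabla_a\phi\rangle\Big|\le C\int(1+|F|)|\omega||\phi|, \tag{4.1}$$
for $\omega\in H^1_{\rm loc}(\frac12B)$ and compactly supported $\phi\in H^1(\frac12B)$. For smooth forms it follows by mollifying $a$. Both sides are continuous in $H^1$, by (3.4) and the following case of the Fefferman–Phong inequality:
$$\int_B|F|v^2\le C\sqrt{\varepsilon_*}\int|\nabla v|^2\qquad\text{for }v\in H_0^1(B). \tag{4.2}$$

### Step 2: a Bochner inequality

Set $u=(1+|F|^2)^{1/2}$ and $\xi=F/u$. The chain rule in the gauge $a$ gives $|\nabla u|,|\nabla_A\xi|\le|\nabla_AF|$. Since $|\xi|\le1$ and $A\in L^2$, both $u$ and $\xi$ lie locally in $L^2_tH^1_x$ in the original gauge.

By convexity,
$$u(t)-u(t-h)\le\langle\xi(t),F(t)-F(t-h)\rangle .$$
Moreover, $\partial_tF=dV+[A\wedge V]$, with $V\in L^2$ and $[A\wedge V]\in L^1$. Multiply the inequality by $\zeta/h$, where $0\le\zeta\in C_c^\infty(Q)$, integrate, and let $h\downarrow0$. We obtain
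$$-\iint u\,\partial_t\zeta\le\iint\langle V,D_A^*(\zeta\xi)\rangle=-\iint\langle D_A^*F,D_A^*(\zeta\xi)\rangle .$$
Apply (4.1) on each slice, using $D_AF=0$ and
$$\langle\nabla_AF,\nabla_A(\zeta\xi)\rangle=\nabla u\cdot\nabla\zeta+\frac\zeta u\big(|\nabla_AF|^2-|\nabla u|^2\big)\ge\nabla u\cdot\nabla\zeta+\zeta u^{-3}|\nabla_AF|^2 .$$
With $\Delta=\operatorname{div}\nabla$, this gives
$$\partial_tu-\Delta u+u^{-3}|\nabla_AF|^2\le Cu^2\qquad\text{weakly on }Q. \tag{4.3}$$

### Step 3: the curvature is bounded

Let $2\le q\le n+2$, and put $u_k=\min(u,k)$ and $v=u\,u_k^{q/2-1}$. Test (4.3) with $\chi^2u\,u_k^{q-2}$, where $\chi\in C_c^\infty(Q)$. Steklov averaging justifies this, since (4.2) shows that $u^2$ lies locally in $L^2_tH^{-1}_x$.

On each slice the resulting right side is
$$C\int u\chi^2v^2\le C\sqrt{\varepsilon_*}\int|\nabla(\chi v)|^2+C\int\chi^2v^2 .$$
For $\varepsilon_*$ small, the gradient term can be absorbed throughout the stated range of $q$. Thus
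$$\operatorname*{ess\,sup}_t\int\chi^2v^2+\iint|\nabla(\chi v)|^2\le C_\chi\iint_{\operatorname{spt}\chi}u^q .$$
Apply the parabolic Sobolev inequality and let $k\to\infty$. We find that $u\in L^q_{\rm loc}$ implies $u\in L^{q(1+2/n)}_{\rm loc}$. After finitely many steps, $u\in L^{n+2}_{\rm loc}$.

Now $u$ is a subsolution of a linear heat equation whose potential $Cu$ is integrable to a power greater than $(n+2)/2$. Hence $u$ is locally bounded [LSU, Chapter III]. The initial $L^2$ bound on $u$ follows from the hypothesis, so all these bounds are independent of $A$. This proves the curvature estimate.

### Step 4: a space-time gauge

Constants $C'$ may now depend on $A$ and on a compact subset of $Q$. Put $N=n+1$. Regard $A$ as a temporal connection $\mathbb A$ in space-time, with curvature $\mathbb F=F+dt\wedge V$.

Test (4.3) with a cutoff for a *Euclidean* ball $\mathcal B_r\subset\mathbb R^N$, moving all derivatives in the first two terms onto the cutoff. Since $u$ is bounded and $|V|\le C|\nabla_AF|$, we obtain
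$$\int_{\mathcal B_r}|\mathbb F|^2\le C'r^{N-2}. \tag{4.4}$$
So Theorem B applies to $\mathbb A$ on a small ball around any point of $Q$. Let $b=g(\mathbb A)$ be the resulting gauge. From now on $F,V,\mathbb F$ are expressed in this gauge. We have
$$db=\mathbb F-b\wedge b,\qquad d^*b=0\qquad\text{locally in }\mathbb R^N. \tag{4.5}$$

By (4.4), $\beta(\mathcal B_r)\le C'r^2$. Iterating (3.2) gives $\alpha(\mathcal B_r)\le C'r^{3/2}$. Consequently, on all small balls near the chosen point,
$$\int_{\mathcal B_r}|\mathbb F|+|b|^2\le C'r^{N-1}.$$
The first-order Riesz potential of a function with this growth is exponentially integrable [GT, Lemma 7.20]. By (4.5), $b$ is locally the sum of a harmonic form and a form bounded by that potential. So $b\in L^q_{\rm loc}$ for every $q<\infty$.

### Step 5: smoothness

Write $b=a+\varphi\,dt$, and let $d,d^*$ now denote the spatial operators. The flow equation and the space-time Bianchi identity read
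$$D_aF=0,\qquad D_a^*F=-V,\qquad\partial_tF+[\varphi,F]=D_aV. \tag{4.6}$$
They imply
$$(\partial_t+dd^*+d^*d)F=d(a\#F)+d^*(a\#F)+b\#\mathbb F. \tag{4.7}$$

Suppose $V\in L^s_{\rm loc}$, with $s\ge2$. Since $F$ is bounded, interior parabolic estimates give $\nabla_xF\in L^{s'}_{\rm loc}$ for every finite $s'$ with $1/s'>1/s-1/(n+2)$. By (4.6), $V\in L^{s'}_{\rm loc}$ as well. Iteration gives $\mathbb F\in L^q_{\rm loc}$ for all $q<\infty$.

Say that a field has *order $k$* if its spatial derivatives up to order $k$ lie in every $L^q_{\rm loc}$, $q<\infty$. Such fields are closed under products. If $b$ and $\mathbb F$ have order $k$, then, successively:

- $b$ has order $k+1$, by the elliptic system (4.5);
- $F$ has order $k+1$, by the spatial elliptic system formed by the first two equations of (4.6);
- $F$ has order $k+2$, by (4.7);
- $V$ has order $k+1$, by (4.6).

So these fields have every order. Time derivatives follow inductively from (4.6) and
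$$\partial_ta=V+D_a\varphi,\qquad\partial_t\varphi=-\textstyle\sum_i\partial_ia_i .$$
Thus $b$ is smooth.

Finally, solve an ODE in $t$ to find a smooth $h$ with $h(b)$ temporal. Both $\mathbb A$ and $(hg)(\mathbb A)$ are temporal, so $\partial_t(hg)=0$ by (2.1). The chosen point is regular. ∎

### Proof of Corollary D

A stationary weak Yang–Mills connection satisfies $D_A^*F_A=0$ and is critical under compactly supported domain variations. The latter condition gives Price's monotonicity formula [Pri]: locally, $e^{Cr}r^{4-n}\int_{B_r(x)}|F_A|^2$ is nondecreasing in $r$.

If this quantity tends to zero at $x$, monotonicity at nearby centres gives $[F_A]_B\le\varepsilon_*$ on a small ball about $x$. A neighbourhood of $x$ embeds isometrically in a closed $n$-manifold. Theorem C, applied to the time-independent solution, shows that $x$ is regular. Since $|F_A|^2$ is locally integrable, the remaining points form an $\mathcal H^{n-4}$-null set.

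For the minimization problem, put a minimizing sequence in the gauges (2.4) on $B_2$. Proposition 2.2 gives a weak limit in $\mathcal A(B_2)$, and the energy is lower semicontinuous. The exterior gauge equivalences are bounded in $H^1$ by (2.1), so they pass to the limit. The limit is therefore a minimizer. Every minimizer is a stationary weak Yang–Mills connection in $B_1$. ∎

## 5. Construction of the flow

For $0<\delta<1$, put $\rho(t)=\delta^{-1}e^{-t/\delta}$. Consider
$$\mathcal W_\delta(A)=\int_0^\infty\rho(t)\Big(\mathcal E(A(t))+\frac\delta2\|\partial_tA\|_2^2\Big)dt$$
on paths $A\in H^1_{\rm loc}([0,\infty);L^2)$ with $A(0)=A_0$. Extend each path by $A_0$ for $t<0$, and regard it as a temporal connection $\mathbb A$ on $M\times\mathbb R$.

The constant path has value $\mathcal E_0$. A minimizing sequence has $\mathbb A$ and $\mathbb F$ bounded in $L^2_{\rm loc}$. By Proposition 2.2 and lower semicontinuity, there is a minimizer $A_\delta$, with value $m_\delta\le\mathcal E_0$. We compute three variations, omitting the subscript $\delta$.

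**Variations of the connection.** Varying in the direction $\rho^{-1}\phi$ gives
$$\iint\langle V,\phi+\delta\partial_t\phi\rangle+\langle F,D_A\phi\rangle=0. \tag{5.1}$$
This holds for smooth $\phi$, and hence for all test sections on $M\times(0,\infty)$.

**Reparametrizations of time** (compare [ST]). Put $K(t)=\|V(t)\|_2^2$ and $H=\mathcal E(A)-\frac\delta2K$. Given $\psi\in C_c^\infty([0,\infty))$, let $\eta=\delta(e^{t/\delta}\psi-\psi(0))$. Then $\eta(0)=0$ and $\eta$ is eventually constant. So $A(t+s\eta(t))$ is a competitor for small $|s|$. Changing variables and differentiating at $s=0$ gives
$$0=\int_0^\infty\rho\Big[\frac\eta\delta\Big(\mathcal E+\frac\delta2K\Big)-\eta'H\Big]dt=\int_0^\infty(\psi K-\psi'H)\,dt-\psi(0)m_\delta .$$
Thus $H(t)=m_\delta-\int_0^tK$ for a.e. $t$. For this representative, $(e^{-t/\delta}H)'=-\rho(\mathcal E+\frac\delta2K)$. The right side is nonpositive and has total integral $-m_\delta$, so $H\ge0$. We conclude that
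$$\int_0^\infty K\le\mathcal E_0,\qquad\mathcal E(A(t))+\int_0^tK\le\mathcal E_0+\frac\delta2K(t)\quad\text{for a.e. }t. \tag{5.2}$$

**Variations of space-time.** Define
$$e=\tfrac12|F|^2,\qquad S(X,X')=\langle\iota_XF,\iota_{X'}F\rangle,\qquad J(X)=\langle V,\iota_XF\rangle .$$
Then $S\ge0$, $\operatorname{tr}S=4e$, and $|J|^2\le2e|V|^2$.

Let $X$ be a spatial vector field and $\psi$ a function, both smooth and compactly supported in $M\times(0,\infty)$. Pull back $\mathbb A$ by the flow of $Y=\rho^{-1}(X+\psi\partial_t)$, lifted using the reference connection. Lemma 2.1(b) turns the result into a competitor without changing the norms of its curvature components.

The integrand of $\mathcal W_\delta$ is $\frac\rho2|\mathbb F|_\delta^2$, where the norm comes from the product metric with $|dt|_\delta^2=\delta$. Take an orthonormal frame $\mathbf e_0=\sqrt\delta\,\partial_t,\mathbf e_1,\dots,\mathbf e_n$. After a change of variables, the variation parameter appears only in smooth coefficients. Differentiating gives
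$$\iint\rho\sum_{i=0}^n\big\langle\iota_{\nabla_{\mathbf e_i}Y}\mathbb F,\iota_{\mathbf e_i}\mathbb F\big\rangle_\delta-\frac12|\mathbb F|^2_\delta\operatorname{div}(\rho Y)=0 .$$
Since $\rho\,\partial_t(\rho^{-1})=1/\delta$, the term $i=0$ contributes $J(X)+\psi|V|^2$ to leading order. The terms $i\ge1$ contribute $\langle S,\nabla X\rangle+J(\nabla\psi)$. Therefore
$$\iint\psi|V|^2+J(\nabla\psi+X)+\langle S,\nabla X\rangle-e\,(\partial_t\psi+\operatorname{div}X)=O(\delta). \tag{5.3}$$
The omitted terms are bounded by $C_{X,\psi}\,\delta\,(|F|^2+|V|^2)$ on a fixed compact set, so (5.2) controls them.

**Passage to the limit.** By (5.2), along a sequence $\delta\to0$, the fields $A_\delta,V_\delta,F_\delta$ converge weakly in $L^2$ on bounded time intervals. Call the limits $A,V,F$. Then $A(t)=A_0+\int_0^tV$.

Apply Proposition 2.2 in space-time. It shows that $F=F_A$. Inserting its approximating test sections into (5.1) gives (1.1). So $A$ is a weak solution.

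We may also assume that, as Radon measures on $M\times(0,\infty)$,
$$e_\delta\rightharpoonup\mu,\qquad|V_\delta|^2\rightharpoonup\sigma,\qquad J_\delta\rightharpoonup\mathcal J .$$
By (5.2), $\mu=\mu_t\,dt$ with $\mu_t(M)\le\mathcal E_0$.

Equation (5.3) with $X=0$ shows that $t\mapsto\int\psi\,d\mu_t$ has locally bounded variation for each $\psi\in C^\infty(M)$. Using a countable dense family of such functions, choose the weakly left-continuous representative of $\mu_t$. Then for all $0<s<t$,
$$\int\psi\,d\mu_t-\int\psi\,d\mu_s=-\int_{M\times[s,t)}\psi\,d\sigma+\nabla\psi\cdot d\mathcal J . \tag{5.4}$$
The inequalities $|J_\delta|\le\frac c2|V_\delta|^2+c^{-1}e_\delta$, for $c>0$, pass to the limit. So the densities with respect to any common dominating measure satisfy
$$|\mathcal J|^2\le2\mu\sigma. \tag{5.5}$$

Lower semicontinuity and (5.2) give
$$\tfrac12|F(t)|^2dx\le\mu_t,\qquad\mu_t(M)+\int_0^t\|V\|_2^2\le\mathcal E_0 \tag{5.6}$$
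for a.e. $t$. Since $A$ is continuous in $L^2$, its curvature is continuous in distributions. Taking limits from the left extends (5.6) to every $t>0$. This proves Theorem A(1).

## 6. The singular set

### Monotonicity

Let $\psi>0$ be smooth in space-time, and suppose $\nabla^2\log\psi\ge-\lambda\,\mathrm{Id}$ for a continuous function $\lambda$. For each $A_\delta$,
$$\psi|V|^2+2J(\nabla\psi)+\langle S,\nabla^2\psi\rangle=\psi\,|V+\iota_{\nabla\log\psi}F|^2+\psi\langle S,\nabla^2\log\psi\rangle\ge-4\lambda\psi e .$$
Use (5.3) with the function $\chi(t)\psi$ and the field $\chi(t)\nabla\psi$, where $\chi\ge0$ has compact support. Letting $\delta\to0$ gives, in distributions,
$$\frac d{dt}\int\psi\,d\mu_t\le\int(\partial_t+\Delta+4\lambda)\psi\,d\mu_t . \tag{6.1}$$

Fix a smooth function $q$ on $M\times M$ that equals the squared distance near the diagonal and is positive off it. Put
$$\psi_{x,r}=r^{4-n}e^{-q(x,\cdot)/4r^2},\qquad\Theta(x,t;r)=\int\psi_{x,r}\,d\mu_{t-r^2}.$$

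Take $\psi=\psi_{x,\sqrt\tau}$, where $\tau=t_0-t\in(0,1]$. Since $|\nabla^2q-2\,\mathrm{Id}|\le Cq$, we may choose $\lambda=(2+Cq)/4\tau$. Direct calculation gives
$$(\partial_t+\Delta+4\lambda)\psi\le\Big(\frac{Cq}\tau+\frac{|\nabla q|^2-4q}{16\tau^2}\Big)\psi\le\frac C{\sqrt\tau}\psi+C .$$
For the last inequality, note that $|\nabla q|^2=4q$ near $x$, and that the exponential dominates every power of $\tau$ where $q\ge\sqrt\tau$.

By left continuity, (6.1) can be integrated between any two times. For $z=(x,t)$, $0<r'\le r\le1$ and $r^2<t$, we obtain
$$\Theta(z;r')\le\Theta^+(z;r):=e^{Cr}\Theta(z;r)+C\mathcal E_0r^2 . \tag{6.2}$$
In particular, $\Theta(z)=\lim_{r\to0}\Theta(z;r)$ exists. We also have
$$r^{4-n}\mu_t(B_r(x))\le C\int\psi_{x,r}\,d\mu_t=C\,\Theta(x,t+r^2;r). \tag{6.3}$$
By (6.2) and the total mass bound, these quantities are bounded uniformly in $x$, $r>0$ and $t\ge t_*$, for each $t_*>0$.

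### Size

Let $Z=\{z:\Theta(z)\ge\varepsilon_0\}$, where $\varepsilon_0=\varepsilon_0(M,G)$ is small.

Suppose $z_0=(x_0,t_0)\notin Z$. Choose a small $r$ with $\Theta^+(z_0;r)<\varepsilon_0$, and put $s=t_0-r^2$. The function $(x,t)\mapsto\Theta^+(x,t;\sqrt{t-s})$ is continuous, because it involves only the fixed measure $\mu_s$. By (6.2), $\Theta(z;r')<\varepsilon_0$ for all $z$ near $z_0$ and all $r'\le r/2$, and also $\Theta(z)<\varepsilon_0$. Thus $Z$ is closed.

By (5.6) and (6.3), $[F(t)]_B\le C\varepsilon_0$ on a small cylinder about $z_0$. Choose $\varepsilon_0$ with $C\varepsilon_0\le\varepsilon_*$. Theorem C gives
$$\Sigma\subset Z .$$

Now let $s>0$, and let $r$ be small depending on $\mathcal E_0$. Suppose $(x_i,t_i)\in Z$, with $t_i\in[s+r^2,s+4r^2]$ and with the points $x_i$ mutually $r$-separated. By (6.2),
$$\frac{\varepsilon_0}2\le\Theta(x_i,t_i;\sqrt{t_i-s})\le r^{4-n}\int e^{-q(x_i,\cdot)/16r^2}d\mu_s .$$
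Separation implies $\sum_ie^{-q(x_i,\cdot)/16r^2}\le C$. So there are at most $C\mathcal E_0r^{4-n}$ such points. The part of $Z$ in this time slab is therefore covered by that many parabolic cylinders of radius $2r$. Both measure estimates in Theorem A(2) follow, and they hold for $Z$ as well as $\Sigma$.

### Rectifiability

**Lemma 6.1** (following [W1]). *Let $\nu$ be a finite measure on $M$ with $\nu(B_r(x))\le\Lambda r^{n-4}$ for all $x,r$. Let $Y$ be closed, with $\mathcal H^{n-4}(Y)<\infty$. If $\lim_{r\to0}\int\psi_{x,r}\,d\nu$ exists and is positive for $\mathcal H^{n-4}$-a.e. $x\in Y$, then $Y$ is $(n-4)$-rectifiable.*

*Proof.* At each such point, Karamata's Tauberian theorem shows that $\lim r^{4-n}\nu(B_r(x))$ exists and is a fixed positive multiple of the given limit; see [W1, Lemma 2.5].

The growth bound gives $\nu\ll\mathcal H^{n-4}$. By differentiation of measures, the restriction of $\nu$ to $Y$ has positive finite $(n-4)$-density almost everywhere with respect to itself. Preiss's theorem [Pre] states that such a measure is carried by a rectifiable set. The rest of $Y$ is $\nu$-null. It is also $\mathcal H^{n-4}$-null, because $\nu$ has positive density at $\mathcal H^{n-4}$-almost all of its points. ∎

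Fix $t>0$, and put
$$\Xi(x,r)=\int_{M\times[t-r^2,t)}\psi_{x,r}\,d\sigma .$$
We have $|\nabla\psi_{x,r}|^2/\psi_{x,r}\le Cr^{-2}\psi_{x,2r}$. Hence (5.4), (5.5) and the uniform bound in (6.3) give, for small $r$,
$$\Big|\int\psi_{x,r}\,d\mu_t-\Theta(x,t;r)\Big|\le\Xi(x,r)+C'\,\Xi(x,r)^{1/2}. \tag{6.4}$$

Let $\sigma_h$ be the projection to $M$ of the restriction of $\sigma$ to $M\times[t-h,t)$. Its mass tends to zero as $h\downarrow0$, because these time intervals have empty intersection. For each $h$,
$$\limsup_{r\to0}\Xi(x,r)\le C\limsup_{r\to0}r^{4-n}\sigma_h(B_r(x)).$$
By Vitali's covering lemma, the set where the left side exceeds $\eta$ has $\mathcal H^{n-4}$-measure at most $C\sigma_h(M)/\eta$. Letting $h\downarrow0$ shows that $\Xi(x,r)\to0$ for $\mathcal H^{n-4}$-a.e. $x$.

By (6.4), $\int\psi_{x,r}\,d\mu_t\to\Theta(x,t)\ge\varepsilon_0$ for almost every $x\in Z_t$. Lemma 6.1 shows that $Z_t$ is rectifiable, and hence so is $\Sigma_t$. This completes the proof of Theorem A(2).

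## 7. The classical solution and infinite time

### Proof of Theorem A(3)

Let $\bar A$ be the classical solution, with curvature $\bar F$ and velocity $\bar V$. Let $A$ be any weak solution with the same initial value that satisfies (1). Work on $[0,T']$ with $T'<T$. Put $w=A-\bar A$, and write $(\cdot,\cdot)$ for the $L^2(M)$ inner product.

Since $A\in H^1_tL^2_x$, the function $(F,\bar F)$ is absolutely continuous. Using (1.1) with test form $\bar V$, we find
$$\begin{aligned}\frac d{dt}(F,\bar F)&=(V,D_A^*\bar F)+(F,D_{\bar A}\bar V)\\&=-2(V,\bar V)+\big([w\wedge(V-\bar V)],\bar F\big)-\big(F-\bar F,[w\wedge\bar V]\big).\end{aligned}$$
Add the energy inequalities for $A$ and $\bar A$, and subtract the time integral of this identity. This gives
$$\frac12\|F-\bar F\|_2^2(t)+\int_0^t\|V-\bar V\|_2^2\le C'\int_0^t\|w\|_2\big(\|V-\bar V\|_2+\|F-\bar F\|_2\big).$$
Also $\|w(t)\|_2^2\le t\int_0^t\|V-\bar V\|_2^2$. Young's inequality and Gronwall's lemma now give $w=0$.

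For the solution constructed in Section 5, the classical energy identity and (5.6) force $\mu_t=\frac12|F(t)|^2dx$ for $0<t<T$. If $F$ stays bounded near $x$ as $t\uparrow T$, then $\Theta(x,T)=0$, so $(x,T)$ is regular. The converse is immediate. ∎

### Proof of Theorem A(4)

Pass to a subsequence with $\mu_{t_k}\rightharpoonup\mu_\infty$. The measure $\sigma$ has finite total mass. So (5.4) and (5.5) show that $\mu_{t_k+s}\rightharpoonup\mu_\infty$, uniformly for bounded $s$. For fixed $r$, therefore,
$$\Theta(x,t_k+s;r)\to\Theta_\infty(x;r):=\int\psi_{x,r}\,d\mu_\infty ,$$
uniformly in $x$ and in bounded $s$.

Hence $\Theta_\infty$ satisfies (6.2), and $\Theta_\infty(x)=\lim_{r\to0}\Theta_\infty(x;r)$ exists everywhere. Put $\Sigma_\infty=\{\Theta_\infty\ge\varepsilon_0\}$. The arguments of Section 6 show that this set is closed and that $\mathcal H^{n-4}(\Sigma_\infty)\le C\mathcal E_0$. Lemma 6.1 shows that it is rectifiable.

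Let $x\notin\Sigma_\infty$. For some fixed $r$ and all large $k$, we have $\Theta^+(y,t;r)<\varepsilon_0$ whenever $y$ is near $x$ and $|t-t_k|\le3$. By (6.2), (6.3) and Theorem C, the solution is regular on a cylinder $B\times(t_k-2,t_k+2)$. Both the ball $B$ and the curvature bound are independent of $k$.

Two local regular gauges differ by a smooth transformation, by (2.1). The regular gauges therefore define a smooth bundle carrying a classical solution. The standard interior estimates for (YM) with bounded curvature [We; W1, Lemma 2.2] bound all covariant derivatives of $F$ on a smaller cylinder.

In radial gauges on a smaller ball, $A(t_k)$ is thus bounded in every $C^m$ and subconverges smoothly. On these cylinders, $V$ has uniformly bounded covariant space-time derivatives and tends to zero in $L^2$. Hence $V(t_k)\to0$, and the limit is Yang–Mills.

Cover $M\setminus\Sigma_\infty$ by countably many such balls and take a diagonal subsequence. By (2.1), the transition functions also subconverge smoothly. Their limits define the required bundle and its Yang–Mills connection. ∎

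## References

- [AK] D. Auckly, L. Kapitanski, *Holonomy and Skyrme's model*, Comm. Math. Phys. 240 (2003).
- [CCH] J. Casey, C. H. Chan, M.-C. Hong, *The Yang–Mills flow in vector bundles over higher dimensional Riemannian manifolds*, arXiv:2610.38124.
- [CG] G.-Q. Chen, T. Giron, *Weak continuity of curvature for connections in $L^p$*, arXiv:2108.13529.
- [CR] R. Caniato, T. Rivière, *Coulomb gauges and regularity for stationary weak Yang–Mills connections in supercritical dimension*, arXiv:2411.19910.
- [CS] Y. Chen, M. Struwe, *Existence and partial regularity results for the heat flow for harmonic maps*, Math. Z. 201 (1989).
- [Do] S. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. 50 (1985).
- [Fe] C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983).
- [Ga] A. Gastel, *Nonuniqueness for the Yang–Mills heat flow*, J. Differential Equations 187 (2003).
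- [Gi] M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
- [Ha] R. Hamilton, *Monotonicity formulas for parabolic flows on manifolds*, Comm. Anal. Geom. 1 (1993).
- [HT] M.-C. Hong, G. Tian, *Asymptotical behaviour of the Yang–Mills flow and singular Yang–Mills connections*, Math. Ann. 330 (2004).
- [Il] T. Ilmanen, *Elliptic regularization and partial regularity for motion by mean curvature*, Mem. Amer. Math. Soc. 108 (1994).
- [KS] C. Kelleher, J. Streets, *Singularity formation of the Yang–Mills flow*, arXiv:1602.03125.
- [LSSW] F.-H. Lin, A. Segatti, Y. Sire, C. Wang, *Heat flow of harmonic maps into CAT(0)-spaces*, arXiv:2601.18046.
- [LSU] O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
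- [MR] Y. Meyer, T. Rivière, *A partial regularity result for a class of stationary Yang–Mills fields in high dimension*, Rev. Mat. Iberoam. 19 (2003).
- [Na] H. Naito, *Finite time blowing-up for the Yang–Mills gradient flow in higher dimensions*, Hokkaido Math. J. 23 (1994).
- [PR1] M. Petrache, T. Rivière, *The resolution of the Yang–Mills Plateau problem in super-critical dimensions*, arXiv:1306.2010.
- [PR2] M. Petrache, T. Rivière, *The space of weak connections in high dimensions*, arXiv:1812.04432.
- [Pre] D. Preiss, *Geometry of measures in $\mathbb R^n$: distribution, rectifiability, and densities*, Ann. of Math. 125 (1987).
- [Pri] P. Price, *A monotonicity formula for Yang–Mills fields*, Manuscripta Math. 43 (1983).
- [Rå] J. Råde, *On the Yang–Mills heat equation in two and three dimensions*, J. Reine Angew. Math. 431 (1992).
- [Si] L. Simon, *Theorems on Regularity and Singularity of Energy Minimizing Maps*, Birkhäuser, 1996.
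- [ST] E. Serra, P. Tilli, *Nonlinear wave equations as limits of convex minimization problems: proof of a conjecture by De Giorgi*, Ann. of Math. 175 (2012).
- [St] M. Struwe, *The Yang–Mills flow in four dimensions*, Calc. Var. PDE 2 (1994).
- [TT] T. Tao, G. Tian, *A singularity removal theorem for Yang–Mills fields in higher dimensions*, J. Amer. Math. Soc. 17 (2004).
- [Uh] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
- [W1] A. Waldron, *Uhlenbeck compactness for Yang–Mills flow in higher dimensions*, arXiv preprint, December 2018.
- [W2] A. Waldron, *Long-time existence for Yang–Mills flow*, Invent. Math. 217 (2019).
- [Wa] Y. Wang, *Sharp estimate of global Coulomb gauge*, arXiv:1808.01685.
- [We] B. Weinkove, *Singularity formation in the Yang–Mills flow*, Calc. Var. PDE 19 (2004).
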